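\documentclass[12pt,twoside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,cite,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title[Time-periodic solutions to C-F equations]{Time-periodic solutions to coagulation-fragmentation equations with power-law coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Time-periodic mass-conserving solutions are constructed for the continuous coagulation-fragmentation equation with homogeneous coefficients, linear fragmentation, and neither source nor sink. The coagulation kernel behaves like $x^\beta y^\alpha$ for $y\ll x$, with $0<\beta<1$ and $1<\beta-\alpha<2$, the overall fragmentation rate is $x^\gamma$, and the fragment distribution is a power law with exponent close to $-2$. Every such kernel, including the free-molecular kernel of aerosol physics, is covered when $\gamma$ is large. Every $\gamma>0$ is covered when $\beta>1/2$ and $\beta-\alpha$ is close to one. The oscillations exist for every mass and have large amplitude, and an open set of initial conditions gives rise to solutions which never converge to equilibrium.
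\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Consider particles which merge in pairs and break spontaneously into several pieces. In the mean-field approximation, their size distribution function $f=f(t,x)\ge0$ solves
\begin{subequations}\label{a1}
\begin{equation}
\partial_t f=\mathcal Cf+\mathcal Ff\ ,\qquad (t,x)\in(0,\infty)^2\ ,
\end{equation}
where
\begin{align}
\mathcal Cf(x)&:=\frac12\int_0^xK(x-y,y)f(x-y)f(y)\dd y-f(x)\int_0^\infty K(x,y)f(y)\dd y\ ,\\
\mathcal Ff(x)&:=-a(x)f(x)+\int_x^\infty a(y)b(x,y)f(y)\dd y\ .
\end{align}
\end{subequations}
Here $K$ is the coagulation kernel, $a$ is the overall fragmentation rate, and $b(\cdot,y)$ is the distribution of the fragments of a particle of size $y$, normalised by $\int_0^yxb(x,y)\dd x=y$. The system is closed, so that the mass $\varrho=\int_0^\infty xf(t,x)\dd x$ should not depend on time. Solutions with this property are available for many coefficients \cite{BLL19,Stew89}. In particular, Lauren\c cot \cite{Laur18} constructs them for the McGrady--Ziff distribution \cite{McZi87}
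\begin{equation}
b_\nu(x,y)=(\nu+2)\frac{x^\nu}{y^{\nu+1}}\ ,\qquad 0<x<y\ ,\label{a2}
\end{equation}
in the range $\nu\in(-2,-1]$, where each breakup produces infinitely many fragments.

The next question is what these solutions do for large times. When fragmentation is strong enough to control the large sizes, the usual expectation is that the two mechanisms come to a balance and that $f(t)$ approaches a stationary solution. Results of this kind are known under the detailed balance condition \cite{AiBa79,LaMi03}, for the discrete equation with small mass \cite{FoMi04}, for a model which is solvable by the Bernstein transform \cite{DLP17}, and, recently, for small perturbations of constant coefficients \cite{BhTh26}. For the classical power laws
\begin{equation}
K(x,y)=x^\alpha y^\beta+x^\beta y^\alpha\ ,\qquad a(x)=a_0x^\gamma\ ,\label{a3}
\end{equation}
and a self-similar $b$, stationary solutions of every mass are constructed in \cite{EMRR05,Laur19} for wide ranges of exponents, by methods which give no information on their stability.

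On the other hand, oscillations have been found in several related models. Pego and Vel\'azquez \cite{PeVe20} prove that a Hopf bifurcation occurs in a finite Becker--D\"oring system in which the largest cluster is atomised into monomers. To our knowledge, this is the rigorous result closest to ours. Formal or numerical evidence is given in \cite{NPSV22} for a Becker--D\"oring model with injection and depletion, in \cite{BMK21} for addition-shattering kinetics, in \cite{BCJRZ12} for coagulation with a source and a sink, and in \cite{BOMSTK18,MKSTB17} for coagulation with collision-induced shattering. The last three works single out the \textsl{non-local} kernels, $\beta-\alpha>1$, for which collisions between particles of very different sizes dominate. We are not aware of a previous construction of a time-periodic solution to \eqref{a1} with homogeneous coefficients.

In this paper we show that such solutions exist, and thus that convergence to equilibrium fails within the classical family \eqref{a2}-\eqref{a3}. We assume that
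\begin{subequations}\label{a4}
\begin{equation}
K(x,y)=K(y,x)=x^\beta y^\alpha k(y/x)\ ,\qquad 0<y\le x\ ,
\end{equation}
with
\begin{equation}
0<\beta<1\ ,\qquad 0<\kappa:=\beta-\alpha-1<1\ ,
\end{equation}
where $k\in C([0,1])\cap C^1((0,1])$ is positive and satisfies, for some $\theta\in(0,1)$,
\begin{equation}
\sup_{v\in(0,1]}v^{1-\theta}|k'(v)|<\infty\ .
\end{equation}
\end{subequations}
Besides \eqref{a3}, this class contains the free-molecular kernel \cite{Frie00}
\begin{equation}
K(x,y)=\left(x^{1/3}+y^{1/3}\right)^2\left(\frac1x+\frac1y\right)^{1/2}\ ,\label{a5}
\end{equation}
for which $\alpha=-1/2$ and $\beta=2/3$. The fragmentation coefficients are
\begin{equation}
a(x)=a_0x^\gamma\ ,\qquad b(x,y)=\frac{b_\nu(x,y)}{1-\zeta^{\nu+2}}\,\mathbf 1_{(\zeta y,y)}(x)\ ,\qquad 0\le\zeta\le(\nu+2)^{1/(\nu+2)}\ ,\label{a6}
\end{equation}
with $a_0>0$, $\gamma>0$, and $\nu\in(-2,-1)$. The choice $\zeta=0$ is \eqref{a2}, while the number of fragments is finite for $\zeta>0$.

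For $q\in\mathbb R$, we write $X_q:=L^1((0,\infty),x^q\mathrm dx)$ and $M_q(f):=\int_0^\infty x^qf(x)\dd x$. The space $X_q$ with its weak topology is denoted by $X_{q,w}$. Weak solutions are defined in Definition~\ref{defc1}.

\begin{theorem}\label{thm1}
Let $\Omega>1$. There are thresholds $\gamma_0(\alpha,\beta,\Omega)>0$ and $\kappa_0(\beta,\gamma,\Omega)>0$ with the following property. Assume \eqref{a4}, \eqref{a6}, and one of the conditions
\begin{itemize}
\item[(A)] $\gamma\ge\gamma_0(\alpha,\beta,\Omega)$;
\item[(B)] $\gamma>0$, $\beta>1/2$, and $\beta-\alpha-1\le\kappa_0(\beta,\gamma,\Omega)$.
\end{itemize}
Then there is $\nu_0\in(-2,-1)$, depending only on $K$, $\gamma$, and $\Omega$, such that, for all $\nu\in(-2,\nu_0]$ and $\varrho>0$, equation \eqref{a1} has a time-periodic weak solution $f$ satisfying $M_1(f(t))=\varrho$ for all $t\ge0$ and
\begin{equation*}
\Omega\,\min_{t\ge0}M_2(f(t))\le\max_{t\ge0}M_2(f(t))<\infty\ .
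\end{equation*}
\end{theorem}

The oscillations are not confined to exceptional initial conditions.

\begin{theorem}\label{thm2}
In the setting of Theorem~\ref{thm1}, let $\nu\in(-2,\nu_0]$ and $\varrho>0$. There are a positive continuous function $W\in X_{1+\alpha}\cap X_{2+2\gamma}$ and a non-empty set $\mathcal U$, relatively open in
\begin{equation*}
\{f\ge0\ :\ M_1(f)=\varrho\ ,\ \|f/W\|_\infty<\infty\}
\end{equation*}
for the norm $\|f/W\|_\infty$, such that each $f^{in}\in\mathcal U$ is the initial value of a mass-conserving weak solution $f\le W$ to \eqref{a1} with
\begin{equation*}
\limsup_{t\to\infty}M_2(f(t))\ge\Omega\,\liminf_{t\to\infty}M_2(f(t))>0\ .
\end{equation*}
In particular, $f(t)$ has no limit as $t\to\infty$, even in the sense of distributions.
\end{theorem}

Condition (A) applies to \eqref{a5}, and condition (B) allows, for instance, $a(x)=x$. When $K$ is given by \eqref{a3} with $\alpha\ge-1$ and $\alpha+\beta\ge0$, and $\zeta>0$, stationary solutions of every mass exist by \cite[Theorem~4.1]{EMRR05}. They then coexist with the periodic solutions of Theorem~\ref{thm1}.

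\begin{remark}
The thresholds $\gamma_0$, $\kappa_0$, and $\nu_0$ are not computed, and we claim neither uniqueness for the initial value problem nor asymptotic stability of an individual periodic orbit. Since $\alpha<0$, the kernels \eqref{a4} do not satisfy the small size condition of \cite{Laur18}, and the existence of the solutions is part of the proof. The method does not apply when $\beta-\alpha\le1$.
\end{remark}

Let us describe the mechanism. When $\eps:=\nu+2$ is small, a breakup turns almost all the mass of a particle into very fine dust. The large particles absorb this dust at once and thereby grow continuously. A few fragments escape absorption and become the seeds of new large particles. We prove that, in suitable units and with $z=x^{1-\beta}$, the limit $\eps\to0$ is the transport equation
\begin{equation}
\partial_tu+G\,\partial_zu=-z^gu\ ,\qquad u(t,0)=R\left(\frac J{R^2}\right)^p\ ,\qquad G=\frac J{nR}\ ,\label{a7}
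\end{equation}
where
\begin{equation}
n:=\frac1{1-\beta}\ ,\quad g:=n\gamma\ ,\quad p:=\frac1\kappa\ ,\quad J:=\int_0^\infty z^{n+g}u\dd z\ ,\quad R:=\int_0^\infty z^{n-1}u\dd z\ .\label{a8}
\end{equation}
The replacement of collisions with small particles by a transport term is a known feature of non-local kernels, see \cite{CFFV23}. Equations such as \eqref{a7} are used to model continuous crystallisers, which are known to be linearly unstable when the nucleation exponent is large \cite{RaLa88,SSK67}. That observation suggested case (B).

We do not use bifurcation theory. In Section~\ref{s2} we follow a solution to \eqref{a7} through a whole cycle: a narrow cohort of particles grows, triggers a short burst of seeds, and is replaced by a narrower cohort. In Section~\ref{s3} we derive a pointwise bound for a truncated version of \eqref{a1} and use it to justify \eqref{a7}, including its boundary condition. This provides a return map on a weakly compact convex set. The Schauder--Tychonoff theorem and a weak compactness argument in the spirit of \cite{EMRR05,Laur18,Stew89} then complete the proofs.

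\section{The limit problem}\label{s2}

In this section, $n>1$, $p>1$, $g>0$, and $r:=2n+2g$.

\subsection{Preliminaries}

We study \eqref{a7} in the time variable $s=\int_0^tG$, in which all particles move at unit speed. We set
\begin{equation*}
m_q(s):=\int_0^\infty z^qu(s,z)\dd z\ ,\quad J:=m_{n+g}\ ,\quad R:=m_{n-1}\ ,\quad G:=\frac J{nR}\ ,\quad F:=J^pR^{1-2p}\ .
\end{equation*}

\begin{definition}\label{defb1}
A solution to the limit problem on $[0,\bar s]$ is a function $u$ such that $0\le u\le C(1+z)^{-r-2}$ for some $C>0$, $m_q$ is continuous for $q\in[0,r]$, $m_n\equiv1$, and
\begin{equation}
u(s,s-\sigma)=\begin{cases}u(0,-\sigma)\,e^{-E(\sigma;0,s)}\ ,&\sigma<0\ ,\\ F(\sigma)\,e^{-E(\sigma;\sigma,s)}\ ,&0<\sigma<s\ ,\end{cases}\label{b1}
\end{equation}
where $E(\sigma;s_1,s_2):=\int_{s_1}^{s_2}(s-\sigma)^gG(s)^{-1}\dd s$.
\end{definition}

We call $\sigma=s-z$ the \textsl{label} of a particle. The \textsl{number} and the \textsl{mass} of a set of labels are its contributions to $m_0$ and $m_n$. Larger particles are removed faster:
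\begin{equation}
E(\sigma;s_1,s_2)\ge\left(\frac{s_2-\sigma}{s_2-\sigma'}\right)^gE(\sigma';s_1,s_2)\ ,\qquad \sigma<\sigma'\le s_1<s_2\ .\label{b2}
\end{equation}
Given $0<2\delta\le\omega\le1/20$, we measure the distance to a narrow cohort by
\begin{equation*}
D(v):=\int_{\{|z-1/2|>\omega\}}\Xi(z)v(z)\dd z\ ,\qquad \Xi(z):=1+(2z)^r\ .
\end{equation*}
Note that $z^q\le\Xi(z)$ for $q\in[0,r]$.

Let $u$ be a solution on $[0,\bar s]$ with $\bar s\le5/4$ and $D(u(0))\le2\delta$, and put $Z=Z(s):=s+1/2$. The labels in $[-1/2-\omega,-1/2+\omega]$ form the \textsl{cohort}, whose sizes lie in $[Z-\omega,Z+\omega]$. The other negative labels are the \textsl{outsiders}, and the positive labels are the \textsl{seeds}. Since $z+s\le Z\max\{1,2z\}$,
\begin{equation}
\text{the outsiders contribute at most }2\delta Z^q\text{ to }m_q(s)\ ,\qquad q\in[0,r]\ .\label{b3}
\end{equation}
Together with Jensen's inequality for the probability measure $z^nu\dd z$, this gives
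\begin{equation}
J\le(Z+\omega)^g+2\delta Z^{n+g}\le\frac H2\ ,\qquad R\ge J^{-1/g}\ ,\qquad H:=2^{n+g+2}\ .\label{b4}
\end{equation}
Also, the initial mass of the cohort is at least $1-\delta$, so that
\begin{equation}
m_{2n}(0)>\mu:=4^{-n}/2\ .\label{b5}
\end{equation}

\begin{proposition}\label{propb2}
Let $\Omega>1$. Assume either that $g$ is large enough, depending on $(n,p,\Omega)$, or that $n>2$ and $p$ is large enough, depending on $(n,g,\Omega)$. There are $0<2\delta\le\omega\le1/20$ such that every solution on $[0,5/4]$ with $D(u(0))\le2\delta$ satisfies
\begin{equation*}
s_*:=\frac54-m_{n+1}\left(\frac34\right)\in\left[\frac9{10},\frac{11}{10}\right]\ ,\qquad D(u(s_*))\le\frac\delta2\ ,\qquad \min_{[0,3/4]}m_{2n}\le\frac\mu{2\Omega}\ .
\end{equation*}
\end{proposition}

It suffices to find $\tau\in[9/20,11/20]$ such that $m_{2n}(\tau)\le\mu/(2\Omega)$ and
\begin{equation}
\begin{gathered}
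\text{the labels outside }[\tau-\omega/2,\tau]\text{ contribute at most }\delta/2\\
\text{to }\int_0^\infty\Xi(z)u(s,z)\dd z\ \text{ for all }\ s\in[3/4,\tau+1/2+\omega]\ .
\end{gathered}\label{b6}
\end{equation}
Indeed, \eqref{b6} implies that $-\delta\le m_{n+1}(3/4)-(3/4-\tau)\le\omega/2+\delta$, whence
\begin{equation*}
\tau+\frac12-\frac\omega2-\delta\le s_*\le\tau+\frac12+\delta\ .
\end{equation*}
At time $s_*$, the labels in $[\tau-\omega/2,\tau]$ thus have sizes in $[1/2-\omega,1/2+\omega]$, and \eqref{b6} gives $D(u(s_*))\le\delta/2$. We now construct $\tau$ in each of the two cases.

\subsection{Large Values of $p$}

Let $n>2$ and $g>0$ be fixed. Here $C$ depends only on $n$ and $g$. We write $F=R\Phi^p$ with $\Phi:=J/R^2$. By \eqref{b1}, $m_q'=qm_{q-1}-m_{q+g}/G$ for $q\in\{n-1,n+g\}$, so that
\begin{equation*}
(\ln\Phi)'=(3n+g)\frac{m_{n+g-1}}{m_{n+g}}-n\frac{m_{n-1}m_{n+2g}}{m_{n+g}^2}-2(n-1)\frac{m_{n-2}}{m_{n-1}}\ .
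\end{equation*}
If every $m_q$ is replaced by $Z^{q-n}$, then $R=1/Z$, $\Phi=Z^{g+2}$, and the right-hand side equals $(g+2)/Z$. Let $Y(s)$ be the contribution of the seeds to $m_{n-2}(s)$. For $s\le3/5$, it also bounds their contribution to all higher moments. By \eqref{b3} and $m_n=1$, each $m_q$ with $q\in[n-2,n+2g]$ is close to $Z^{q-n}$ when $\omega$ and $Y$ are small. Hence there is $\eta_0=\eta_0(n,g)>0$ such that, if $\omega\le\eta_0$, $s\le3/5$, and $Y(s)\le\eta_0$, then
\begin{equation}
(\ln\Phi)'(s)\ge1\ ,\qquad \frac12\le R(s)\le3\ ,\qquad \left|\Phi(s)^{1/(g+2)}-Z(s)\right|\le\frac1{100}\ .\label{b7}
\end{equation}
We fix $\omega\le\min\{\eta_0,1/20\}$ with $\omega^n\le\mu/(4\Omega)$, and set $\delta:=\omega/2$ and $\iota:=p^{-1/2}$.

Let $[0,\tau_0]$ be the largest subinterval of $[0,3/5]$ containing $0$ on which $\ln\Phi\le-\iota$ and $Y\le\eta_0$. On this interval $F\le3e^{-\sqrt p}$, so that $Y\le\eta_0/2$ for large $p$. By \eqref{b7}, we then have $|\tau_0-1/2|\le1/50$ and $\ln\Phi(\tau_0)=-\iota$.

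Put $\tau_1:=\tau_0+3\iota$. For any given $L>0$ and all sufficiently large $p$,
\begin{equation}
\int_{\tau_0}^{\tau_1}F(\sigma)\dd\sigma\ge L\ .\label{b8}
\end{equation}
Otherwise $Y\le\eta_0/2+L(3\iota)^{n-2}\le\eta_0$ on $[\tau_0,\tau_1]$, because $n>2$. Then \eqref{b7} gives $\ln\Phi\ge\iota$ on $[\tau_0+2\iota,\tau_1]$, and the integral is at least $\iota e^{\sqrt p}/2>L$, a contradiction.

Set $\tau:=\tau_1+\omega/4$. For large $p$, we have $\tau\in[9/20,11/20]$ and $\tau_0\ge\tau-\omega/2$. Let $s\in[\tau,5/4]$. The labels in $[\tau_0,\tau_1]$ have sizes at least $\omega/4$ and mass at most one, so that \eqref{b2} and \eqref{b8} yield
\begin{equation*}
L(\omega/4)^ne^{-E(0;0,s)}\le1\ .
\end{equation*}
Since $E(\sigma;0,s)\ge E(0;0,s)$ for $\sigma<0$, the contribution of all labels smaller than $\tau_0$ to $\int\Xi u(s)\dd z$ is at most
\begin{equation*}
\Delta:=C\left(L^{-1}\omega^{-n}+e^{-\sqrt p}\right)\ .
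\end{equation*}
We choose $L$, and then $p$, so large that $\Delta\le\min\{\delta/4,\mu/(4\Omega),(1-(4/5)^g)/2\}$. In particular, $m_{2n}(\tau)\le\Delta+\omega^n\le\mu/(2\Omega)$.

The labels larger than $\tau_0$ have sizes at most $4/5$. Therefore $J\le J_1:=(1+(4/5)^g)/2<1$ on $[\tau,5/4]$, and \eqref{b4} gives $R\ge1$ and $F\le J_1^p$ there. The labels larger than $\tau$ thus contribute at most $CJ_1^p\le\delta/4$ to $\int\Xi u(s)\dd z$ for large $p$, and \eqref{b6} follows.

\subsection{Large Values of $g$}

Let $n>1$ and $p>1$ be fixed. Here $c$ and $C$ are positive constants depending only on $n$ and $p$, the notation $A\asymp B$ means $cB\le A\le CB$, and $g$ is assumed to be large. We take
\begin{equation*}
\omega:=\frac1g\ ,\qquad \delta:=g^{-N}\ ,\qquad N:=2+\frac{2p+n+2}{p-1}\ .
\end{equation*}
By \eqref{b4}, $J\le CZ^g$, $R\ge c$, and $F\le CJ^p$ on $[0,5/4]$.

\smallskip
\noindent\textit{Step 1: the seeds are not removed while the cohort is present.} Let $M(s)$ be the mass of the cohort. Let $\tau$ be the first time at which $M=\delta$, with $\tau:=3/5$ if there is none in $[0,3/5]$. For $s\le\tau$,
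\begin{equation*}
\delta\le M(s)\le Ce^{-E(-1/2+\omega;0,s)}\ ,
\end{equation*}
and the seeds have sizes at most $s\le3(Z-\omega)/5$. Hence $E(\sigma;\sigma,s)\le(3/5)^g\ln(C/\delta)\le\delta$ for $0<\sigma<s\le\tau$. We introduce
\begin{equation*}
S(s):=\int_0^sF(\sigma)(s-\sigma)^n\dd\sigma\ ,\qquad V(s):=\frac{S'(s)}n=\int_0^sF(\sigma)(s-\sigma)^{n-1}\dd\sigma\ ,
\end{equation*}
and note that $V$ is non-decreasing. Using \eqref{b3}, we obtain on $[0,\tau]$
\begin{equation}
|M+S-1|\le C\delta\ ,\qquad S\le2\ ,\qquad J\asymp MZ^g\ ,\qquad R\asymp1+V\ .\label{b9}
\end{equation}
With $Q:=Z^{g/2}g^{-n/(2p)}$, this gives
\begin{equation}
F\asymp g^nM^pQ^{2p}(1+V)^{1-2p}\quad\text{ on }[0,\tau]\ .\label{b10}
\end{equation}
We shall also use that $e^{-gy}\le Q(s-y)/Q(s)\le e^{-gy/3}$ for $0\le y\le s\le3/5$.

\smallskip
\noindent\textit{Step 2: the burst.} Let $[0,\tau_0]$ be the largest subinterval of $[0,\tau]$ containing $0$ on which $M\ge1/2$. For $s\in[1/g,\tau_0]$, we restrict the integral defining $V(s)$ to $(s-1/g,s)$ and infer from \eqref{b10} that $V\ge cQ^{2p}(1+V)^{1-2p}$. Since $Q\le1$ on $[0,1/g]$, it follows that $1+V\ge cQ$ on $[0,\tau_0]$. Inserting this bound into \eqref{b10} and integrating, we find
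\begin{equation}
cQ\le1+V\ ,\qquad F\le Cg^nQ\ ,\qquad V\le CQ\ ,\qquad S\le CQ/g\label{b11}
\end{equation}
on $[0,\tau_0]$.

For $s\in[1/g,\tau_0]$, we also have $2\ge S(s)\ge\int_{s-1/g}^sV\dd\sigma\ge(cQ(s)-1)/g$. Thus $Q(\tau_0)\le Cg$, which forces $\tau_0\le1/2+C(\ln g)/g$ and therefore $M(\tau_0)=1/2$. Then $S(\tau_0)\ge1/3$ by \eqref{b9}, and \eqref{b11} gives $Q(\tau_0)\ge cg$ and $V(\tau_0)\ge cg$. As $S\le2$ and $S'\ge nV(\tau_0)$ on $[\tau_0,\tau]$, we conclude that $\tau-\tau_0\le C/g$. Consequently,
\begin{equation}
M(\tau)=\delta\ ,\qquad Q(\tau)\asymp g\ ,\qquad |\tau-1/2|\le C\frac{\ln g}g\ .\label{b12}
\end{equation}
The first inequality in \eqref{b11} now holds on $[0,\tau]$, and so do the other three. It follows that
\begin{equation}
m_0(\tau)\le Cg^n\ ,\qquad m_{2n}(\tau)\le C(\delta+g^{-n})\le\frac\mu{2\Omega}\ .\label{b13}
\end{equation}

Set $\sigma_1:=\tau-\omega/4$. On $[\sigma_1,\tau]$ we have $V\asymp Q\asymp g$. For $s\in[\sigma_1,\tau-\omega/8]$, \eqref{b9} then gives $M(s)\ge S(\tau)-S(s)-C\delta\ge c$, whence $F(s)\ge cg^{n+1}$ by \eqref{b10}. Therefore,
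\begin{equation}
\text{at time }\tau\text{, the number of the labels in }[\sigma_1,\tau]\text{ is at least }cg^n\ .\label{b14}
\end{equation}

\smallskip
\noindent\textit{Step 3: removal of the older particles.} Let $\tau_1:=\tau+C_*/g$. By \eqref{b14}, the mass of the labels in $[\sigma_1,\tau]$ at time $\tau_1$ is at least $cC_*^ne^{-E(\sigma_1;\tau,\tau_1)}$. Since it cannot exceed one, we can fix $C_*=C_*(n,p)$ such that $E(\sigma_1;\tau,\tau_1)\ge1$. For a label $\sigma=\sigma_1-d$ with $d\ge\omega/4$, \eqref{b2} implies that
\begin{equation*}
E(\sigma;\tau,\tau_1)\ge(1+cgd)^g\ge(1+c/4)^{g-1}(1+d)\ge5g(1+d)\ .
\end{equation*}
For $s\le5/4$, the size of such a particle is at most $1+d$, and $\Xi(1+d)\le2e^{3g(1+d)}$. In view of \eqref{b13},
\begin{equation}
\begin{gathered}
\text{the labels smaller than }\tau-\omega/2\text{ contribute at most }e^{-g}\\
\text{to }\int_0^\infty\Xi(z)u(s,z)\dd z\ \text{ for all }\ s\in[\tau_1,5/4]\ .
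\end{gathered}\label{b15}
\end{equation}

\smallskip
\noindent\textit{Step 4: the late seeds.} On $[\tau,\tau_1]$, the mass of the cohort is at most $C\delta$. Hence $J\le C\delta Z^g+s^g\le C\delta g^{2+n/p}$ there, by \eqref{b3} and \eqref{b12}. On $[\tau_1,5/4]$, \eqref{b15} gives $J\le e^{-g}+(4/5)^g$. Since $F\le CJ^p$, the choice of $N$ ensures that
\begin{equation*}
\int_\tau^{5/4}F(\sigma)\dd\sigma\le C\delta^pg^{2p+n}+C(4/5)^g\le\frac\delta g\ .
\end{equation*}
For $s\le\tau+1/2+\omega$, the labels larger than $\tau$ have sizes at most $1/2+\omega$, and $\Xi(1/2+\omega)\le C$. Combining this with \eqref{b15} proves \eqref{b6}. The proof of Proposition~\ref{propb2} is complete.

\section{Periodic solutions}\label{s3}

From now on, $K$ and $\gamma$ are fixed and $n$, $g$, $p$ are given by \eqref{a8}. We define $\gamma_0$ and $\kappa_0$ so that Proposition~\ref{propb2} applies under (A) or (B), recalling that $n>2$ if and only if $\beta>1/2$. The numbers $\omega$, $\delta$, $H$, and $\mu$ are those of Section~\ref{s2}.

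\subsection{Preliminaries}

\begin{definition}\label{defc1}
A weak solution to \eqref{a1} is a non-negative function
\begin{equation*}
f\in C([0,\infty);X_{1,w})\cap L^\infty_{loc}([0,\infty);X_{1+\alpha}\cap X_{1+\gamma})
\end{equation*}
such that, for every Lipschitz continuous $\vartheta$ on $[0,\infty)$ with $\vartheta(0)=0$,
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int_0^\infty\vartheta f\dd x&=\frac12\int_0^\infty\!\!\int_0^\infty K(x,y)\left[\vartheta(x+y)-\vartheta(x)-\vartheta(y)\right]f(x)f(y)\dd y\dd x\\
&\qquad-\int_0^\infty a(y)\left[\vartheta(y)-\int_0^y\vartheta(x)b(x,y)\dd x\right]f(y)\dd y
\end{align*}
in the sense of distributions on $(0,\infty)$.
\end{definition}

Since $1+\alpha<\beta<1$, the two integrals converge and are bounded by multiples of $M_{1+\alpha}(f)M_\beta(f)$ and $M_{1+\gamma}(f)$, respectively. Taking $\vartheta(x)=x$ shows that weak solutions conserve mass.

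We set
\begin{equation*}
\eps:=\nu+2\ ,\qquad \Lambda:=\eps^\kappa\ ,\qquad \xi:=x/\eps\ ,\qquad k_0:=\kappa\left(n\Gamma(1+p)\right)^\kappa\ .
\end{equation*}
The change of unknown $f\mapsto Af(ct,\ell x)$ multiplies $\varrho$ by $A\ell^{-2}$, $a_0$ by $c\ell^\gamma$, and $K$ by $c\ell^{\alpha+\beta+1}/A$. Since $\alpha+\beta\ne1+\gamma$, these three factors can be prescribed arbitrarily. We may therefore assume that $\varrho=1$, that $a_0=1-\zeta^\eps$, and that the coagulation kernel is $\Lambda K$ with $k(0)=k_0$.

\subsection{Approximation}

We say that $(\eps,\zeta,h)$ is \textsl{admissible} if $0<\eps<\min\{1,\gamma\}$, $0\le\zeta\le\eps^{1/\eps}$, and $0<h\le\eps^{1/\eps}$. Let $I_h:=(h,1/h)$ and $\chi(v):=\min\{1,2(1-v)_+\}$, and define
\begin{gather*}
K_h(x,y):=\Lambda\chi(h(x+y))K(x,y)\ ,\qquad a_h(x):=x^\gamma\left(1-\max\{h/x,\zeta\}^\eps\right)\ ,\\
\mathcal Bf(x):=\eps x^{\eps-2}\int_x^{x/\zeta}y^{1+\gamma-\eps}f(y)\dd y\ ,
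\end{gather*}
with $x/0:=\infty$. Extending $f$ by zero outside $I_h$, we consider, for $x\in I_h$,
\begin{equation}
\begin{split}
\partial_tf(x)&=\int_0^{x/2}K_h(x-y,y)f(x-y)f(y)\dd y\\
&\qquad-f(x)\left(\int_0^\infty K_h(x,y)f(y)\dd y+a_h(x)\right)+\mathcal Bf(x)\ .
\end{split}\label{c1}
\end{equation}
This is \eqref{a1} with no production of sizes outside $I_h$, and it conserves mass. The coefficients are bounded, and the mass controls the $L^1$-norm. Hence each non-negative $f^{in}\in L^\infty(I_h)$ generates a unique non-negative solution $f\in C^1([0,\infty);L^\infty(I_h))$.

If a bounded sequence of initial conditions converges weakly-$\star$ in $L^\infty(I_h)$, then so do the solutions, locally uniformly in time. This follows from the Arzel\`a--Ascoli theorem and uniqueness, since tensor products pass to weak-$\star$ limits.

For a solution to \eqref{c1} with unit mass, we put
\begin{equation*}
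J:=M_{1+\gamma}(f)\ ,\qquad R:=M_\beta(f)\ ,\qquad P:=k_0\Lambda M_{1+\alpha}(f)\ .
\end{equation*}
As before, $R\ge J^{-1/g}$ by Jensen's inequality.

\subsection{Pointwise Estimates}

Let $m:=2\gamma+4$. For constants $A_1\le A_2$ and $X\ge1$ to be chosen, we define $W:=W_1+W_2$, where
\begin{equation*}
W_1(x):=A_1\eps^{1-\kappa}x^{\eps-2-\alpha}(1+\xi)^{-m}\ ,\qquad W_2(x):=A_2x^{-\beta}\min\{1,(X/x)^m\}\ .
\end{equation*}
The function $W_1$ accounts for the dust, and $W_2$ for the seeds and the large particles. Direct computations give
\begin{equation}
\Lambda M_{1+\alpha}(W_1)\le2A_1\ ,\qquad M_\beta(W_1)+M_{2+2\gamma}(W_1)\le CA_1\eps\ ,\label{c2}
\end{equation}
with $C$ independent of $\eps$. Moreover, $W_2\in X_q$ for $\beta-1<q\le2+2\gamma$, a range which contains $0$ and $1+\alpha$. We also note that
\begin{equation}
x^{\beta-1}=\xi^\kappa\Lambda x^\alpha\ ,\qquad \frac{W_1(x)}{W_2(x)}=\frac{A_1}{A_2}\,\frac{x^\eps\xi^{\kappa-1}(1+\xi)^{-m}}{\min\{1,(X/x)^m\}}\ .\label{c3}
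\end{equation}

\begin{lemma}\label{lemc2}
There are $A_1$, $A_2\ge4^{n+1}/\omega$, $X$, and $\eps_0>0$ with the following property. Let $(\eps,\zeta,h)$ be admissible with $\eps\le\eps_0$, and let $f$ be a solution to \eqref{c1} with unit mass. If $f(0)\le W$ and $J\le H$ on $[0,\bar t]$, then $f\le W$ on $[0,\bar t]$.
\end{lemma}

\begin{proof}
In this proof, $C$, $C_1$, and $c_1$ do not depend on $A_1$, $A_2$, $X$, or $(\eps,\zeta,h)$. The smallness of $\eps$ is fixed last. By continuity in time, it suffices to prove that $f\le W$ on any interval $[0,t']\subset[0,\bar t]$ on which $f\le2W$.

We view \eqref{c1} as a linear equation for $f$ in which $f(y)$ and $\mathcal Bf$ are given. This equation satisfies the comparison principle, and $W$ is a supersolution provided that
\begin{equation}
\Gamma_1+\Gamma_2+\mathcal Bf\le(\mathcal A_0+a_h)W\quad\text{ on }I_h\ ,\label{c4}
\end{equation}
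where $\mathcal A_0(x):=\int_{x/2}^\infty K_h(x,y)f(y)\dd y$ and
\begin{equation*}
\Gamma_i(x):=\int_0^{x/2}\left[K_h(x-y,y)W_i(x-y)-K_h(x,y)W_i(x)\right]f(y)\dd y\ .
\end{equation*}

We first estimate $\Gamma_i$. For $y\le x$, the function $x\partial_x\ln(K(x,y)W_i(x))$ is bounded. In addition, $\chi(hx)-\chi(h(x+y))\le2y/x$ on $I_h$, and $\Lambda M_{1+\alpha}(f)\le5A_1$ for small $\eps$ by \eqref{c2}. Therefore,
\begin{equation}
\Gamma_i\le C_1A_1x^{\beta-1}W_i\ ,\qquad i=1,2\ .\label{c5}
\end{equation}
When $x\le X$, there is a cancellation in $\Gamma_2$. The cut-off $\chi$ is then inactive for small $\eps$, and $K(x,y)W_2(x)=A_2y^\alpha k(y/x)$. Since $|k(y/(x-y))-k(y/x)|\le C(y/x)^{1+\theta}$ for $y\le x/2$, we get
\begin{equation}
\begin{split}
\Gamma_2&\le Cx^{\beta-1}W_2\,\Lambda\int_0^xy^{1+\alpha}(y/x)^\theta W(y)\dd y\\
&\le C\left(A_1\eps+A_2\Lambda x^{1-\kappa}\right)x^{\beta-1}W_2=C\left(A_1\eps^{1-\kappa}x^\kappa+A_2x\right)\Lambda x^\alpha W_2\ .
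\end{split}\label{c6}
\end{equation}

\noindent\textit{Small sizes.} Let $x\le x_0$, where $x_0\in(0,1)$. We have $R\ge H^{-1/g}$, while the sizes outside $(x/2,1/(4h))$ contribute at most $A_2x_0+o(1)$ to $R$ as $\eps\to0$. If $A_2x_0$ and $\eps$ are small enough, it follows that
\begin{equation*}
\mathcal A_0(x)\ge3c_1\Lambda x^\alpha\ .
\end{equation*}
We show that each term on the left-hand side of \eqref{c4} is at most $c_1\Lambda x^\alpha W$.

First, using $W_1$ for $x\le\eps$ and $W_2$ for $\eps\le x\le1$, we see that
\begin{equation*}
\mathcal Bf\le(1+H)\eps x^{\eps-2}\le\frac{2^m(1+H)}{A_1}\Lambda x^\alpha W\ ,
\end{equation*}
and we take $A_1:=2^m(1+H)/c_1$.

Next, $\Gamma_1\le C_1A_1\xi^\kappa\Lambda x^\alpha W_1$ by \eqref{c3} and \eqref{c5}. This is sufficient for $\xi\le\xi_1:=(c_1/(C_1A_1))^p$. For $\xi\ge\xi_1$, \eqref{c3} gives $\xi^\kappa W_1\le(A_1/A_2)\max\{1,1/\xi_1\}W_2$, and we fix $A_2\ge\max\{A_1,4^{n+1}/\omega\}$ large enough to conclude.

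Finally, the required bound on $\Gamma_2$ follows from \eqref{c6} once $x_0$ is fixed small enough and $\eps$ is small.

\noindent\textit{Large sizes.} For $x\ge x_0$ and small $\eps$, we have $a_h\ge x^\gamma/2$. We fix $X\ge1$ such that $4C_1A_1\le X^{1+\gamma-\beta}$. On $[X,1/h)$, \eqref{c5} gives $\Gamma_1+\Gamma_2\le x^\gamma W/4$. Moreover, $W_1\le W_2$ there by \eqref{c3}, so that $\mathcal Bf\le4\eps x^\gamma W_2$. On $[x_0,X]$, it follows from \eqref{c3}, \eqref{c5}, and \eqref{c6} that $\Gamma_1+\Gamma_2+\mathcal Bf\le o(1)$ uniformly as $\eps\to0$, whereas $x^\gamma W_2$ has a positive lower bound. Thus \eqref{c4} holds in both ranges.
\end{proof}

\subsection{The Limit $\nu\to-2$}

The constants $A_1$, $A_2$, and $X$ are now fixed, and $C$ may depend on them.

\begin{proposition}\label{propc3}
Let $(\eps_j,\zeta_j,h_j)$ be admissible with $\eps_j\to0$, and let $t_j\to\bar t<\infty$. Let $f_j$ be solutions to \eqref{c1} with unit mass such that $f_j\le W$ and $J_j\le H$ on $[0,t_j]$, where $W$ is defined with $\eps=\eps_j$. Set $f_j(t):=f_j(t_j)$ for $t>t_j$. Along a subsequence, there is a weakly continuous function $f$ with $0\le f\le W_2$ such that
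\begin{equation}
\int_0^\infty\vartheta f_j(t)\dd x\longrightarrow\int_0^\infty\vartheta f(t)\dd x\ ,\quad\text{ locally uniformly in }t\ge0\ ,\label{c7}
\end{equation}
for every measurable $\vartheta$ with $|\vartheta(x)|\le C(x^\beta+x^{2+2\gamma})$. Furthermore, with $J:=M_{1+\gamma}(f)$ and $R:=M_\beta(f)$, the function $u$ defined by
\begin{equation*}
u(s(t),x^{1-\beta}):=nx^\beta f(t,x)\ ,\qquad s(t):=\int_0^t\frac{J}{nR}\dd t'\ ,
\end{equation*}
solves the limit problem on $[0,s(\bar t)]$.
\end{proposition}

\begin{proof}
We omit the index $j$ on $\eps$, $\zeta$, and $h$. All error terms below are uniform in $t\in[0,t_j]$. By \eqref{c2}, $P_j$ is bounded. If $\vartheta\in C_c^2([0,\infty))$ vanishes at zero, then
\begin{equation}
\frac{\mathrm d}{\mathrm dt}\int_0^\infty\vartheta f_j\dd x=\int_0^\infty\left(\mathcal G\vartheta-\mathcal A\vartheta-a_h\vartheta\right)f_j\dd x+\int_{I_h}\vartheta\,\mathcal Bf_j\dd x\ ,\label{c8}
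\end{equation}
where the growth term and the absorption rate are
\begin{equation*}
\mathcal G\vartheta(x):=\int_0^xK_h(x,y)[\vartheta(x+y)-\vartheta(x)]f_j(y)\dd y\ ,\qquad \mathcal A(x):=\int_x^\infty K_h(x,y)f_j(y)\dd y\ .
\end{equation*}
The bound $f_j\le W$ implies that
\begin{align*}
\Lambda\int_0^\infty y^{1+\alpha}\min\{1,y/x\}^\theta f_j(y)\dd y&\le C\Lambda\left(1+\ln_+(1/\xi)\right)\ ,\\
\int_0^\infty y^\beta\min\{1,x/y\}^\theta f_j(y)\dd y&\le C(\eps+x^\theta)\ .
\end{align*}
We combine these estimates with Taylor's formula and the inequality $|k(v)-k_0|\le Cv^\theta$. For $x$ in a bounded set and large $j$, we obtain
\begin{align}
\left|\mathcal G\vartheta(x)-P_jx^\beta\vartheta'(x)\right|&\le C\Lambda\left(1+\ln_+(1/\xi)\right)x^\beta\sup_{[x,2x]}\left(|\vartheta'|+x|\vartheta''|\right)\ ,\label{c9}\\
\left|\mathcal A(x)-k_0R_j\Lambda x^\alpha\right|&\le C(\eps+x^\theta)\Lambda x^\alpha\ .\label{c10}
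\end{align}
Next, put $\ell_0:=\eps^{1/\eps-1}$. If $x\in[\ell_0,\sqrt\eps]$, then $x\in I_h$ and $(\sqrt\eps,1/\eps)\subset(x,x/\zeta)$. Since $y^{-\eps}\to1$ uniformly on $(\sqrt\eps,1/\eps)$, we deduce that
\begin{equation}
\begin{split}
\mathcal Bf_j(x)&\le C\eps x^{\eps-2}\quad\text{ for all }x\ ,\\
\mathcal Bf_j(x)&=\eps x^{\eps-2}(J_j+o(1))\quad\text{ uniformly for }x\in[\ell_0,\sqrt\eps]\ .
\end{split}\label{c11}
\end{equation}

\smallskip
\noindent\textit{Step 1: the large particles.} For $\vartheta\in C_c^2((0,\infty))$, \eqref{c8}--\eqref{c11} give
\begin{equation*}
\frac{\mathrm d}{\mathrm dt}\int_0^\infty\vartheta f_j\dd x=\int_0^\infty\left(P_jx^\beta\vartheta'-x^\gamma\vartheta\right)f_j\dd x+o(1)\ .
\end{equation*}
This provides equicontinuity in time, and \eqref{c7} follows from the Arzel\`a--Ascoli theorem, the bound $f_j\le W$, and \eqref{c2}. In particular, $M_1(f)=1$, and $J_j\to J$ and $R_j\to R$ uniformly, the limits being continuous and positive.

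There is nothing more to prove if $\bar t=0$. Otherwise, we may assume that $P_j$ converges weakly-$\star$ in $L^\infty(0,\bar t)$ to some $P$, and then
\begin{equation}
\frac{\mathrm d}{\mathrm dt}\int_0^\infty\vartheta f\dd x=\int_0^\infty\left(Px^\beta\vartheta'-x^\gamma\vartheta\right)f\dd x\ .\label{c12}
\end{equation}
Approximating $x\mapsto x$ by test functions with uniformly bounded derivatives, and using $M_1(f)=1$, we find $P=J/R$.

\smallskip
\noindent\textit{Step 2: the dust.} We claim that $P_j\to P$ strongly in $L^1(0,\bar t)$. Fix $q\in(1,2)$ and a non-negative $\varphi\in C_c^2((1,q))$ with $\int\varphi(v)\dd v/v=1$. For $\ell\in[\ell_0,\eps^2]$, we set
\begin{equation*}
\vartheta_\ell(x):=x\varphi(x/\ell)\ ,\qquad U_\ell(t):=\int_0^\infty\vartheta_\ell f_j(t)\dd x\ .
\end{equation*}
Since $\vartheta_\ell'$ is bounded independently of $\ell$,
\begin{equation*}
\int_0^\infty|\mathcal G\vartheta_\ell|f_j\dd x\le CP_j\int_{\ell/2}^{2\ell}x^\beta W\dd x\le C\left(\eps\ell^\eps(\ell/\eps)^\kappa+\ell\right)=o(\eps\ell^\eps)\ .
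\end{equation*}
Moreover, $\Lambda\ell^\alpha\ge\eps^{\alpha+\beta-1}\to\infty$. It then follows from \eqref{c8}, \eqref{c10}, and \eqref{c11} that
\begin{equation*}
U_\ell'\ge\eps\ell^\eps(J-o(1))-k_0\Lambda\ell^\alpha(R+o(1))U_\ell\ ,
\end{equation*}
uniformly in $\ell$. Fix $t\in(0,\bar t)$. The relaxation rate in this inequality tends to infinity, and $J$ and $R$ are continuous, so that
\begin{equation*}
k_0\Lambda\ell^\alpha U_\ell(t)\ge\eps\ell^\eps(P(t)-o(1))\ ,
\end{equation*}
again uniformly in $\ell$. We integrate with respect to $\mathrm d\ell/\ell$ over $[\ell_0,\eps^2]$. By Fubini's theorem, the integral of the left-hand side is at most $q^{|\alpha|}P_j(t)$, whence
\begin{equation*}
q^{|\alpha|}P_j(t)\ge\left(\eps^{2\eps}-\eps^{1-\eps}\right)(P(t)-o(1))\ .
\end{equation*}
Letting $j\to\infty$ and then $q\to1$ gives $\liminf_jP_j(t)\ge P(t)$. Thus $(P-P_j)_+\to0$ in $L^1(0,\bar t)$. As $\int_0^{\bar t}(P_j-P)\dd t\to0$, the claim follows.

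\smallskip
\noindent\textit{Step 3: the seeds.} Let $\vartheta\in C_c^2([0,\infty))$ be equal to one near zero, and let $\rho>0$. We use \eqref{c8} with the test function
\begin{equation*}
\Theta(x):=\vartheta(x)\Psi_\rho(\xi)\ ,\qquad \Psi_\rho(\xi):=\exp\left(-\rho\,\xi^{-\kappa}/\kappa\right)\ .
\end{equation*}
Since $\int\Psi_\rho(\xi)W_1\dd x\le C\eps^{1-\beta}$ and $W_2\in X_0$, we have $\int\Theta f_j\dd x\to\int\vartheta f\dd x$, whatever the value of $\rho$. The choice of $\Psi_\rho$ is dictated by the identity
\begin{equation*}
x^\beta\partial_x\left[\Psi_\rho(\xi)\right]=\rho\Lambda x^\alpha\Psi_\rho(\xi)\ .
\end{equation*}
We also have
\begin{equation}
\Lambda x^\alpha W(x)\dd x\le C\left(\xi^{-2}+\xi^{-1-\kappa}\right)\mathrm d\xi\ ,\label{c13}
\end{equation}
so that $Y_j:=\Lambda\int x^\alpha\Theta f_j\dd x$ satisfies $|Y_j|\le C_\rho$, with $C_\rho$ locally bounded in $\rho\in(0,\infty)$.

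For small $x$, where $\vartheta=1$ on $[x,2x]$,
\begin{equation*}
x^\beta\sup_{[x,2x]}\left(|\Theta'|+x|\Theta''|\right)\le C\Lambda x^\alpha\Psi_{\rho/4}(\xi)\ ,
\end{equation*}
and the left-hand side is bounded on the rest of the support of $\vartheta$. By \eqref{c13} and dominated convergence, the errors in \eqref{c9} and \eqref{c10} therefore contribute $o(1)$ to \eqref{c8}. Similarly, by \eqref{c11} and the change of variable $x=\eps\xi$,
\begin{equation*}
\int_{I_h}\Theta\,\mathcal Bf_j\dd x\longrightarrow J\int_0^\infty\Psi_\rho(\xi)\frac{\mathrm d\xi}{\xi^2}=J\,\Gamma(1+p)\left(\frac\kappa\rho\right)^p=\frac Jn\left(\frac{k_0}\rho\right)^p\ .
\end{equation*}
Collecting these facts, we obtain
\begin{equation*}
\frac{\mathrm d}{\mathrm dt}\int_0^\infty\Theta f_j\dd x=\int_0^\infty\left(P_jx^\beta\vartheta'-x^\gamma\vartheta\right)f\dd x+\frac Jn\left(\frac{k_0}\rho\right)^p+(\rho P_j-k_0R_j)Y_j+o(1)\ .
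\end{equation*}
Owing to Step~2, it follows that, for $0\le t'<t''<\bar t$,
\begin{multline*}
\left|\left[\int_0^\infty\vartheta f\dd x\right]_{t'}^{t''}-\int_{t'}^{t''}\left(\int_0^\infty\left(Px^\beta\vartheta'-x^\gamma\vartheta\right)f\dd x+\frac Jn\left(\frac{k_0}\rho\right)^p\right)\mathrm dt\right|\\
\le C_\rho\int_{t'}^{t''}|\rho P-k_0R|\dd t\ .
\end{multline*}
Hence $t\mapsto\int\vartheta f\dd x$ is Lipschitz continuous. We now take $\rho=k_0R(t')/P(t')$, divide by $t''-t'$, and let $t''\to t'$. This shows that \eqref{c12} holds for such test functions with the additional term $J(P/R)^p/n$ on its right-hand side.

In the variable $z=x^{1-\beta}$, the velocity $Px^\beta$ becomes $P/n=G$, and the incoming flux is $J(P/R)^p/n=GF$. Thus $u$ is a bounded weak solution to the linear transport problem \eqref{a7} with continuous data $G>0$ and $F$. Such a solution is given by the method of characteristics, that is, by \eqref{b1}. The remaining requirements of Definition~\ref{defb1} follow from $f\le W_2$ and $m_q=M_{q/n}(f)$.
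\end{proof}

\subsection{The Return Map}

Fix $\eta>0$ such that $\eta^{1-\beta}\le1/4$ and $2\int_0^\eta W_2\dd x\le\delta$. We define
\begin{equation*}
D_\eta(f):=\int_\eta^\infty\mathbf 1_{\{|x^{1-\beta}-1/2|>\omega\}}\,\Xi(x^{1-\beta})f(x)\dd x
\end{equation*}
and
\begin{equation*}
\mathcal Z_h:=\left\{f\in L^\infty(I_h)\ :\ 0\le f\le W\ ,\ M_1(f)=1\ ,\ D_\eta(f)\le\delta\right\}\ .
\end{equation*}
This set is convex, and it is compact and metrisable for the weak-$\star$ topology. For small $\eps$, it contains the multiple $f_0$ of $x^{-\beta}\mathbf 1_{\{|x^{1-\beta}-1/2|\le\omega\}}$ with unit mass. Indeed, $D_\eta(f_0)=0$, and $f_0\le W_2/2$ because $A_2\ge4^{n+1}/\omega$.

Given $f^{in}\in\mathcal Z_h$, let $f$ be the corresponding solution to \eqref{c1}, and put $s(t):=\int_0^tJ/(nR)\dd t'$. We have $J(0)\le1+\delta<H$. Let $\bar t$ be the first time at which $J=H$ or $s=5/4$. By Lemma~\ref{lemc2}, $f\le W$ on $[0,\bar t]$, so that $R\le C$ there. Since $R^{-g}\le J\le H$, this gives
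\begin{equation}
C^{-1}\le s'(t)\le C\ ,\qquad t\in[0,\bar t]\ ,\label{c14}
\end{equation}
with $C$ independent of $(\eps,\zeta,h)$ and $f^{in}$. In particular, $\bar t\le T_+:=5C/4$. We denote the inverse function of $s$ by $t(\cdot)$.

\begin{lemma}\label{lemc4}
There is $\eps_1\in(0,\eps_0]$ such that, if $(\eps,\zeta,h)$ is admissible with $\eps\le\eps_1$ and $f^{in}\in\mathcal Z_h$, then
\begin{itemize}
\item[(a)] $s(\bar t)=5/4$ and $s_*:=5/4-M_{2-\beta}\big(f(t(3/4))\big)\in[4/5,6/5]$;
\item[(b)] $f(t_*)\in\mathcal Z_h$, where $t_*:=t(s_*)$;
\item[(c)] $M_2(f^{in})\ge\mu$ and $\min_{[0,t_*]}M_2(f)\le\mu/\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume for contradiction that one of these properties fails along a sequence $(f_j)$ with $\eps_j\to0$. We apply Proposition~\ref{propc3} with $t_j=\bar t_j$ and obtain a solution $u$ to the limit problem. By \eqref{c7} and the choice of $\eta$, it satisfies $D(u(0))\le2\delta$.

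According to \eqref{b4}, the limit of $J_j(\bar t_j)$ is at most $H/2$. Hence $s_j(\bar t_j)=5/4$ for large $j$, and $u$ is defined on $[0,5/4]$. The functions $s_j$ converge uniformly, and so do their inverses by \eqref{c14}. Since $M_{2-\beta}$ corresponds to $m_{n+1}$, the numbers $s_{*,j}$ converge to the time $s_*$ of Proposition~\ref{propb2}, which proves (a) for large $j$. Using \eqref{c7} once more,
\begin{equation*}
\lim_{j\to\infty}D_\eta(f_j(t_{*,j}))\le D(u(s_*))\le\delta/2\ .
\end{equation*}
Together with Lemma~\ref{lemc2} and mass conservation, this gives (b) for large $j$. Finally, $M_2$ corresponds to $m_{2n}$, so that (c) follows for large $j$ from \eqref{b5} and Proposition~\ref{propb2}. This is a contradiction.
\end{proof}

We set $\nu_0:=\eps_1-2$, decreasing $\eps_1$ if necessary so that $\eps_1<\min\{1,\gamma\}$ and $f_0\in\mathcal Z_h$. By \eqref{c14} and Lemma~\ref{lemc4}, the return time satisfies $0<T_-\le t_*\le T_+$, with bounds which do not depend on $h$ or $f^{in}$.

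\subsection{Convergence}

From now on, $\eps\le\eps_1$ and $\zeta$ are fixed. We first explain how the truncation is removed.

Let $(f_h)$ be solutions to \eqref{c1} with unit mass such that $f_h\le W$ on $[0,\infty)$. If $\vartheta$ is Lipschitz continuous with $\vartheta(0)=0$, then, for $y\le x$,
\begin{equation*}
K_h(x,y)\,|\vartheta(x+y)-\vartheta(x)-\vartheta(y)|\le C\|\vartheta'\|_\infty x^\beta y^{1+\alpha}\ .
\end{equation*}
The fragmentation term tested against $\vartheta$ is bounded by $2\|\vartheta'\|_\infty M_{1+\gamma}(W)$. Since $W\in X_{1+\alpha}\cap X_{2+2\gamma}$, the functions $t\mapsto\int\vartheta f_h(t)\dd x$ are Lipschitz continuous, uniformly in $h$. Consequently, along a sequence $h\to0$, the quotient $f_h(t)/W$ converges weakly-$\star$ in $L^\infty(0,\infty)$ to a limit $f(t)/W$, locally uniformly in $t$.

The truncated coefficients converge pointwise and are dominated as above, so that we can pass to the limit in the weak formulation. Thus $f\le W$ is a weak solution to \eqref{a1} with unit mass, and $M_2(f_h)\to M_2(f)$ locally uniformly.

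\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix $h\in(0,\eps^{1/\eps}]$. The flow of \eqref{c1} and the moments of its solutions depend continuously on $f^{in}\in\mathcal Z_h$ for the weak-$\star$ topology. By \eqref{c14}, the same is true of $t(3/4)$, $s_*$, and $t_*$. Owing to Lemma~\ref{lemc4}, $f^{in}\mapsto f(t_*)$ is therefore a continuous map from $\mathcal Z_h$ into itself, and it has a fixed point by the Schauder--Tychonoff theorem.

By uniqueness for \eqref{c1}, the corresponding solution $f_h$ is periodic, with a period $T_h\in[T_-,T_+]$. It satisfies $f_h\le W$ and
\begin{equation*}
\max_{[0,T_+]}M_2(f_h)\ge\mu\ ,\qquad \min_{[0,T_+]}M_2(f_h)\le\mu/\Omega\ .
\end{equation*}
We let $h\to0$ along a sequence for which $T_h\to T$. The limit is a $T$-periodic weak solution with unit mass which satisfies the same two inequalities. Undoing the scaling completes the proof.
\end{proof}

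\begin{proof}[Proof of Theorem~\ref{thm2}]
We set
\begin{equation*}
\mathcal U:=\left\{f\ge0\ :\ M_1(f)=1\ ,\ \|f/W\|_\infty<1\ ,\ D_\eta(f)<\delta\right\}\ .
\end{equation*}
This set is relatively open and contains $f_0$. Let $f^{in}\in\mathcal U$. For small $h$, the function $f^{in}\mathbf 1_{I_h}/M_1(f^{in}\mathbf 1_{I_h})$ belongs to $\mathcal Z_h$, and we denote the corresponding solution to \eqref{c1} by $f_h$.

Iterating Lemma~\ref{lemc4} shows that $f_h\le W$ for all times, and that every time interval $I$ of length $2T_+$ contains a complete cycle. Hence
\begin{equation*}
\max_IM_2(f_h)\ge\mu\ ,\qquad \min_IM_2(f_h)\le\mu/\Omega\ .
\end{equation*}
Both inequalities persist as $h\to0$, and the limit $f$ is a weak solution with $f(0)=f^{in}$. The bounds $f\le W$ and $M_1(f)=1$ also keep $M_2(f)$ away from zero.

Finally, if $f(t)$ converged in the sense of distributions as $t\to\infty$, then $M_2(f(t))$ would converge as well, because $f(t)\le W\in X_2$. This is excluded by the two inequalities above.
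\end{proof}

\end{document}
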